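# The Widom-Rowlinson model: The Eyring-Kramers law for condensation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Widom-Rowlinson model of unit disks on a two-dimensional torus, with particles created and annihilated according to a heat-bath dynamics. At fixed supersaturation and large inverse temperature $\beta$, we determine the average time that the vapour needs to condense, up to a factor $1+o(1)$. It equals a constant times $\beta^{-1/3}\exp(\beta\Phi-\beta^{1/3}\Psi)$, and the rescaled condensation time is asymptotically exponential. The surface entropy $\Psi$ and the prefactor are explicit in terms of two parameter-free numbers, the free energy and the mobility of a one-dimensional interface made of parabolas. The main step is a homogenisation estimate for the dynamics of this interface. It needs no spectral gap and allows for unbounded birth rates.

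*MSC 2020.* 60J45, 60K35, 60D05, 82C21, 82C26.

## 1 Model, results and background

### 1.1 Introduction and outline

A supersaturated vapour condenses once a fluctuation has produced a *critical droplet*. Nucleation theory predicts the rate of this event as the equilibrium weight of the droplet times a kinetic factor. We prove such a formula for the Widom-Rowlinson model [20], a continuum fluid whose phase transition was established by Ruelle [15] and by Chayes, Chayes and Kotecký [6].

Our starting point is the work of den Hollander, Jansen, Kotecký and Pulvirenti [9] on the critical droplet in equilibrium. They found its shape and its leading-order free energy $\beta\Phi$, bounded the correction of order $\beta^{1/3}$ from both sides, and conjectured that this correction has a sharp constant $\Psi$. Their stated aim, deferred to a companion paper, is a corrected Arrhenius formula for the crossover time. We obtain this formula together with its full prefactor.

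Section 1.2 defines the dynamics and Section 1.3 the two constants. Section 1.4 states the results and discusses the literature. Section 1.5 describes the rest of the paper.

### 1.2 The dynamic Widom-Rowlinson model

Fix $\kappa\in(1,\infty)$ and put
$$r_c=\frac1{\kappa-1},\quad R_c=r_c+1,\quad \Phi_\kappa(R)=\pi R^2-\kappa\pi(R-1)^2,\quad \Phi=\Phi_\kappa(R_c)=\frac{\pi\kappa}{\kappa-1},\quad G_\kappa=\frac{\kappa^{2/3}}{\kappa-1}.$$
Let $\mathbb T$ be the square torus of fixed side length $L>\pi R_c$. A configuration $\gamma$ is a finite subset of $\mathbb T$. Its *halo* is the union of the closed unit disks centred at its points, and $V(\gamma)$ is the area of the halo. We write $\gamma\pm z$ for adding or removing a particle, and
$$D_zf(\gamma)=f(\gamma)-f(\gamma-z),\qquad \Gamma(f)=\sum_{z\in\gamma}(D_zf)^2 .$$

Each particle dies at rate $1$, and particles are born at rate $\kappa\beta\,e^{-\beta[V(\gamma+z)-V(\gamma)]}\,dz$. This is the heat-bath dynamics at $\kappa$ times the coexistence activity. It is reversible with respect to the unnormalised Gibbs measure
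$$\mu=e^{-\beta V}\sum_{k\ge0}\frac{(\kappa\beta)^k}{k!}\,\mathrm{Leb}^{\otimes k},\qquad \mu(\{\emptyset\})=1 .$$
We start from $\emptyset$. The *crossover time* $\tau$ is the hitting time of the set $\blacksquare$ of configurations whose halo is $\mathbb T$.

### 1.3 Key quantities: entropy and mobility of the interface

Under magnification, the surface of the droplet becomes the *parabolic interface model* introduced in [9]. For $\gamma\subset\mathbb R^2$, with points $z=(s_z,y_z)$, put
$$p_z(s)=y_z-\tfrac12(s-s_z)^2,\qquad H(s)=\max_{z\in\gamma}p_z(s).$$
The *cell* of $z$ is the interval $\{s:p_z(s)=H(s)\}$. The particle $z$ is *exposed* if its cell has positive length, and is an *apex* if $s_z$ lies in the interior of its cell. Its *depth* is $H(s_z)-y_z$. We order particles by abscissa. Exposed particles and their cells come in the same order.

A *segment* is a pair $v<w$. It has displacement $(w-v,\frac12(w^2-v^2))$ and weight
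$$(w-v)\,e^{-(w^3-v^3)/6}\,dv\,dw.\tag{1.1}$$
An *arch* is a finite sequence of segments $(v_i,w_i)_{i\le k}$ such that $v_1<0<w_k$ and, for $i<k$, both $v_{i+1}<w_i$ and $0\notin(v_{i+1},w_i)$. Its length is $T=\sum_i(w_i-v_i)$. Let $\mathfrak a$ be the measure on arches given by the product of the weights (1.1). The *free energy* $\alpha$ is defined by
$$\int e^{-\alpha T}\,d\mathfrak a=1 .\tag{1.2}$$

Concatenate independent arches with law $q=e^{-\alpha T}\mathfrak a$ into a stationary renewal process on the line. Place a particle at each endpoint of a segment. These particles are all exposed, and the apexes are the endpoints of the arches. Add a Poisson process of intensity $1$ on $\{z:p_z\le H\}$. This defines a law $\mathbb P$ on configurations modulo vertical shifts.

A function $g$ is *local* if it is bounded, measurable and invariant under vertical shifts, and if for some $r$ it depends only on $H|_{[-r,r]}$ and on the particles with $|s_z|\le r$ and depth at most $r$. Let $g_s$ be its horizontal translate by $s$. A *flow* is a function $\omega(\gamma,z)$, $z\in\gamma$. Put
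$$\langle\omega,\omega'\rangle=\mathbb E\sum_{z:\,s_z\in[0,1]}\omega\,\omega',\qquad \nabla g=\int D_zg_s\,ds,\qquad \omega_g=\int D_zH(s)\,ds+\nabla g .$$
The *mobility* is given by the Green-Kubo type variational formula
$$M=\inf_{g\text{ local}}\|\omega_g\|^2.\tag{1.3}$$

### 1.4 The crossover time

**Theorem 1.1 (Free energy and mobility).** *Equation (1.2) has a unique solution $\alpha$. Moreover, $\alpha>\frac12$ and $0<M<\infty$.*

**Theorem 1.2 (Eyring-Kramers law).** *Let $\Psi=2\pi\alpha G_\kappa$. As $\beta\to\infty$,*
$$E_\emptyset[\tau]=[1+o(1)]\,\frac{4\pi^2\kappa^{4/3}}{M(\kappa-1)^3\,|\mathbb T|}\;\beta^{-1/3}\exp\big(\beta\Phi-\beta^{1/3}\Psi\big).$$

**Theorem 1.3 (Exponential law).** *As $\beta\to\infty$, $\tau/E_\emptyset[\tau]$ converges in law to an exponential variable of mean $1$.*

**Remark 1.4 (Nucleation theory).** With $\lambda=G_\kappa\beta^{1/3}$, the nucleation rate per unit area is asymptotic to
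$$\frac{M\lambda^{-2}}{2\pi}\cdot\frac{\beta(\kappa-1)}{2\pi}\,e^{-\beta\Phi+\beta^{1/3}\Psi}.$$
Here $M\lambda^{-2}$ plays the role of the growth rate of the unstable mode, as in Langer's theory [12]. The second factor is $\beta$ times the pressure difference between the phases, divided by $2\pi$. This is the universal two-dimensional prefactor predicted by Voloshin [19]; see also Münster and Rutkevich [14].

**Remark 1.5 (Relation to the equilibrium problem).** The constant $\Psi$ is the surface entropy whose existence is conjectured in [9, Section 1.5]; see Remark 5.4. From [9] we take the $\beta^{1/3}$ scaling, the interface model, and the ideas of using renewal theory and of removing the first Fourier mode by centring. The proofs do not rely on the results of [9]. Our condition on $L$ is slightly stronger than the one imposed there.

**Remark 1.6 (Broader context).**

(a) Sharp prefactors are known for diffusions (Bovier, Eckhoff, Gayrard and Klein [3]) and for lattice models with a critical droplet of bounded size (Bovier and Manzo [4]); see the monograph [2]. For the large droplets of the planar Ising model in a weak field, Schonmann and Shlosman [16] found the exponential rate. We know of no published Eyring-Kramers law for a continuum fluid with short-range interaction and a critical droplet containing a diverging number of particles.

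(b) Formula (1.3), and the construction of local functions by conditional expectation in Section 6, follow Varadhan's non-gradient method [18, 11]. That method normally uses a diffusive spectral gap; see Bannai and Sasada [1]. Here the boundedness of the equilibrium potential takes its place. Test flows that are only approximately divergence-free are reviewed by Seo [17].

(c) Envelopes of random parabolas also describe random convex hulls; see Calka, Schreiber and Yukich [5].

### 1.5 Outline of the paper

Section 2 reduces the theorems to a capacity estimate and treats the macroscopic landscape. Section 3 explains the prefactor heuristically. Section 4 studies the interface on a ring, and Section 5 compares the droplet with that interface. Section 6 contains the homogenisation estimate. Section 7 computes the capacity. Appendix A proves three lemmas stated in Section 4.

Throughout,
$$\lambda=G_\kappa\beta^{1/3},\qquad \ell=2\pi\lambda,\qquad \Omega=\ell^{3/2}/2\pi,$$
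so that $\lambda^3=\beta R_c^2r_c$. A quantity is *negligible* if it is $O(\ell^{-k})$ for every $k$. The letter $C$ denotes constants that do not depend on $\beta$.

## 2 Shape of the critical droplet and absence of traps

Section 2.1 recalls the potential theory. Section 2.2 shows that only disk-shaped droplets matter. Section 2.3 shows that the system spends almost all of the crossover time in the empty state.

### 2.1 Reduction to the capacity

Let $\mathcal E(f)=\int\Gamma(f)\,d\mu$. Let $h(\gamma)$ be the probability of reaching $\emptyset$ before $\blacksquare$ from $\gamma$, and put $\mathrm{cap}=\mathcal E(h)$. The total birth rate is bounded and $\emptyset$ is a positive recurrent atom. The following standard facts therefore apply (see [2, Chapter 7] and [8]).

- The capacity is the minimum of $\mathcal E(f)$ over bounded $f$ with $f(\emptyset)=1$ and $f|_\blacksquare=0$.
- For bounded $f$ vanishing on $\blacksquare$ we have $\mathcal E(f,h)=f(\emptyset)\,\mathrm{cap}$.
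- The expected occupation measure up to time $\tau$, starting from $\emptyset$, is $h\mu/\mathrm{cap}$.

We will prove the following two statements.

**Proposition 2.1 (Capacity).** $\mathrm{cap}=[1+o(1)]\,M\,|\mathbb T|\,\beta(\kappa-1)\,\ell^{-2}e^{-\beta\Phi+\alpha\ell}$.

**Proposition 2.2 (No traps).** *If $\mathrm{cap}\le e^{-\beta\Phi+o(\beta)}$, then $\int h\,d\mu=1+o(1)$.*

*Proof of Theorems 1.2 and 1.3.* The time spent in $\emptyset$ before $\tau$ is a geometric sum of exponential variables. Hence it is exponential, and its mean is $1/\mathrm{cap}$. By the two propositions, the remaining time has mean $o(1/\mathrm{cap})$. Insert $\ell=2\pi G_\kappa\beta^{1/3}$. ∎

### 2.2 Localisation near the critical disk

For compact $F\subset\mathbb T$, let $F^t$ be its closed $t$-neighbourhood and put $J(F)=|F^1|-\kappa|F|$. Let $\pi_F$ be the Poisson law of intensity $\kappa\beta$ on $F$. The non-empty compact sets form a compact space under the Hausdorff distance $d_H$. On this space $|F^1|$ is continuous and $|F|$ is upper semicontinuous. On $\{d_H(\gamma,F)<\delta\}$ we have
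$$\mu\le\exp\big(\kappa\beta|F^\delta|-\beta|F^{1-\delta}|\big)\,\pi_{F^\delta}.\tag{2.1}$$
As $\delta\downarrow0$, the exponent divided by $\beta$ tends to $-J(F)$.

Let $B_r(o)$ be the closed disk of radius $r$ around $o$, and put $\mathcal N_\varepsilon(o)=\{\gamma:d_H(\gamma,B_{r_c}(o))<\varepsilon\}$. Let $\mu^\sharp=\mu(d\gamma)\sum_{z\in\gamma}\delta_z$ be the measure on pairs $(\gamma,z)$. In terms of $\gamma'=\gamma-z$,
$$\mu^\sharp=\mu(d\gamma')\,\kappa\beta\,e^{-\beta D_zV}dz.\tag{2.2}$$

**Lemma 2.3.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. For large $\beta$, the pairs with*
$$V(\gamma-z)\le\pi R_c^2+\delta,\qquad V(\gamma)\ge\pi R_c^2-\delta,$$
*for which no $\mathcal N_\varepsilon(o)$ contains both $\gamma$ and $\gamma-z$, have $\mu^\sharp$-measure at most $e^{-\beta(\Phi+\delta)}$.*

*Proof.* On $\mathbb T$, disks are the only minimisers of perimeter among sets of a given area less than $L^2/\pi$ [10]. Suppose that $|F^1|\le\pi R_c^2$. By the coarea formula, $\frac d{dt}\sqrt{|F^t|/\pi}\ge1$ for almost every $t\in(0,1)$. Hence $|F|\le\pi r_c^2$. In case of equality almost every $F^t$ is a disk of radius $r_c+t$. Then $F$ lies in a disk of radius $r_c$, and therefore equals it.

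Consider the lower semicontinuous function $|(F\cup\{z\})^1|-\kappa|F|$ under the constraints $|F^1|\le\pi R_c^2\le|(F\cup\{z\})^1|$. It is at least $\Phi$, with equality only if $z\in F=B_{r_c}(o)$ for some $o$. By compactness, if $\delta$ is small it exceeds $\Phi+2\delta$ on the closure of the set of $(\gamma-z,z)$ in the statement. Cover this closure by finitely many small neighbourhoods. On each of them bound (2.2) as in (2.1). ∎

### 2.3 Growth of droplets

**Lemma 2.4.** *Let $G\subset F$ be non-empty and compact, and put $F_t=F\cup G^t$. Suppose that $J(F_t)\le J^*$ for $0\le t\le t_1$. Then, for bounded $f$,*
$$|\pi_{F_{t_1}}f-\pi_Ff|^2\le C\beta e^{\beta J^*}\mathcal E(f).$$
*If moreover $F_{t_1}=\mathbb T$ and $f|_\blacksquare=0$, then $\pi_F(f^2)\le C\beta e^{\beta J^*}\mathcal E(f)$ for large $\beta$.*

*Proof.* For $z\in F_t$ we have $\pi_{F_t}(d\gamma')\,\kappa\beta\,dz\le e^{\beta J^*}\mu^\sharp$. Adding Poisson points in the order of their distance $t(z)$ to $G$ gives
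$$\pi_{F_{t_1}}f-\pi_Ff=\kappa\beta\int_{F_{t_1}\setminus F}\pi_{F_{t(z)}}\big[f(\cdot+z)-f\big]\,dz.$$
The first claim follows by Cauchy-Schwarz.

The Poisson Poincaré inequality [13, Theorem 18.7] states that $\mathrm{Var}_{\pi_A}f\le\kappa\beta\int_A\pi_A[(f(\cdot+z)-f)^2]\,dz$. It gives $\mathrm{Var}_{\pi_{F_t}}f\le e^{\beta J^*}\mathcal E(f)$. Since $\pi_{\mathbb T}(\blacksquare)\ge\frac12$, we have $(\pi_{\mathbb T}f)^2\le2\mathrm{Var}_{\pi_{\mathbb T}}f$. The second claim follows. ∎

The function $t\mapsto J(B_t)$ increases on $[0,r_c]$ and does not increase afterwards, even when $B_t$ wraps around the torus. Indeed, with $a(t)=|B_t|$, the ratio $a'(t)/t$ is non-increasing. So $a'(t+1)\le\kappa a'(t)$ for $t\ge r_c$. For $r$ near $r_c$ we have $J(B_r)=\Phi-\pi(\kappa-1)(r-r_c)^2$, and Lemma 2.4 yields
$$\big|\pi_{B_r}h-\mathbf 1_{\{r<r_c\}}\big|^2\le C\beta\,e^{-\beta\pi(\kappa-1)(r-r_c)^2}\,e^{\beta\Phi}\mathrm{cap}.\tag{2.3}$$

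*Proof of Proposition 2.2.* By compactness, it suffices to find for each non-empty compact $F$ a neighbourhood $\mathcal O$ with $\int_{\mathcal O}h\,d\mu\to0$. If $J(F)>0$, use (2.1).

Suppose that $J(F)\le0$. Let $G$ minimise $J$ among the non-empty compact subsets of $F$, so that $J(G)\le0=J(\emptyset)$. The functional $J$ is submodular and translation invariant. Hence, for every compact $A$ and every translate $G'$ of $G$,
$$J(A\cup G')\le J(A)+J(G')-J(A\cap G')\le J(A).$$
Iterating and using lower semicontinuity, we get $J(F^\delta\cup G^t)\le J(F^\delta)$ for all $t$ and $\delta$.

Choose $\delta$ with $|F^{1+\delta}|-|F^{1-\delta}|\le\Phi/2$, and let $\mathcal O$ be the $\delta$-neighbourhood of $F$. For $u\in(0,1]$ we have $\mathcal E(h\wedge u)\le\mathcal E(h\wedge u,h)=u\,\mathrm{cap}$. By (2.1) and Lemma 2.4,
$$u^2\mu(\mathcal O\cap\{h>u\})\le C\beta e^{\beta\Phi/2}\,u\,\mathrm{cap}.$$
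Divide by $u^2$ and integrate over $u\ge e^{-(\kappa|\mathbb T|+1)\beta}$. For smaller $u$, use that $\mu$ has mass at most $e^{\kappa\beta|\mathbb T|}$. We obtain $\int_{\mathcal O}h\,d\mu\le C\beta^2e^{\beta\Phi/2}\mathrm{cap}+e^{-\beta}$, which tends to $0$. ∎

## 3 Intermezzo: heuristics for the prefactor

This section is not used in the proofs.

In suitable polar coordinates, the surface of the droplet is a parabolic interface $H$ on a ring of length $\ell$. The curvature of the droplet tilts its law by $\exp(\int H^2/2\lambda^2)$. This tilt makes the constant mode $\xi=\Omega^{-1}\int H$ unstable, with weight $e^{\xi^2/2}$. It cancels the cost of the first Fourier mode, which is a translation. The remaining modes contribute $\prod_{k\ge2}(1-k^{-2})^{-1}=2$.

If $\xi$ diffuses with coefficient $M\ell/\Omega^2$, then Kramers' one-dimensional formula gives Proposition 2.1. The instantaneous quadratic variation of $\xi$ would give $\|\omega_0\|^2$ in place of $M$. However, a birth at the surface tends to be undone by a death shortly afterwards. The corrector $g$ in (1.3) accounts for this.

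Every local corrector yields an upper bound on the capacity. The main difficulty is to show that correctors depending on the whole surface do no better.

## 4 Stochastic geometry I: the parabolic interface on a ring

Section 4.1 expresses the interface through its exposed particles. Section 4.2 states its equilibrium properties.

### 4.1 Contour representation

We work on the cylinder $(\mathbb R/\ell\mathbb Z)\times\mathbb R$, and apply the definitions of Section 1.3 to periodic lifts. Let $Q$ be the product of the Poisson law of intensity $1$ on $\{y<0\}$ and the measure $\sum_k\mathrm{Leb}^{\otimes k}/k!$ on $\{y>0\}$. Put
$$Y=\int_0^\ell H\,ds,\qquad m=Y/\ell,\qquad \xi=Y/\Omega,\qquad U=\frac12\int_0^\ell H'^2\,ds,\qquad \nu=e^{-Y}Q .$$
The Mecke formula [13, Theorem 4.1] gives
$$\int\sum_{z\in\gamma}\phi(\gamma-z,z)\,d\nu=\iint\phi(\gamma,z)\,e^{-[Y(\gamma+z)-Y(\gamma)]}\,dz\,d\nu.\tag{4.1}$$

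Let $(s_i,y_i)_{i\le N}$ be the exposed particles, with increments $(\vartheta_i,\Delta y_i)$. Put $v_i,w_i=\Delta y_i/\vartheta_i\mp\vartheta_i/2$. The $i$-th cell is $[s_i-w_{i-1},s_i-v_i]$, so these particles are all exposed exactly when $v_{i+1}<w_i$ for all $i$. The other particles lie below the curve $H^-$ that interpolates the exposed particles with second derivative $1$. Integrating them out gives the weight $\exp(-\int(H-H^-))$. A direct computation shows that
$$\int(H-H^-)\,ds=\sum_i\Big(\frac{(\Delta y_i)^2}{2\vartheta_i}+\frac{\vartheta_i^3}{24}\Big)=\sum_i\frac{w_i^3-v_i^3}6=U.\tag{4.2}$$
Since $d\vartheta\,d\Delta y=(w-v)\,dv\,dw$, we recover (1.1). Given the exposed particles, the others form a Poisson process below $H^-$.

In particular $\nu$ is invariant under vertical shifts. We write
$$\nu=Z_\ell\,dm\otimes\mathbb P_\ell,\qquad \bar\nu=d\xi\otimes\mathbb P_\ell,$$
where $\mathbb P_\ell$ is a probability law on configurations modulo vertical shifts.

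### 4.2 Equilibrium estimates

The next three lemmas are proved in Appendix A.

**Lemma 4.1 (Partition function).** *Equation (1.2) has a unique solution, and $\alpha>\frac12$. Under $q$, the length and the number of segments have exponential tails. Moreover,*
$$Z_\ell=[1+o(1)]\frac{e^{\alpha\ell}}{\sqrt{2\pi\ell}},\qquad \mathbb E_\ell\,e^{N+U/2}\le e^{C\ell}.$$

A *piece* is the part of a configuration between two apexes, together with its horizontal position.

**Lemma 4.2 (Ring and line).** *For pieces with displacement $(t,y)$ and $t\le\ell/2$, the intensity measure under $\mathbb P_\ell$ has a density $\rho_\ell(t,y)\le C$ with respect to the one under $\mathbb P$. This density tends to $1$ locally uniformly. The $\mathbb P_\ell$-probability that some arch is longer than $\log^2\ell$ is negligible. Uniformly in the piece, so is*
$$\rho_\ell(t,y)\,\mathbb P_\ell(\text{some arch outside the piece is longer than }\log^2\ell\mid\text{piece}).$$

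Expand $H=m+\sum_{k\ge1}A_k\cdot e_k$, where $A_k\in\mathbb R^2$ and $e_k(s)=\frac{\sqrt\lambda}{k\sqrt\pi}(\cos\frac{ks}\lambda,\sin\frac{ks}\lambda)$. With $S=\sum_{k\ge2}|A_k|^2/k^2$, we have
$$\sum_k|A_k|^2=2U,\qquad \lambda^{-2}\int H^2\,ds=\xi^2+|A_1|^2+S.\tag{4.3}$$
By Lemma 4.1 we can fix $C_0$ with $\mathbb E_\ell[e^{U/3};U>C_0\ell]\le e^{-\ell}$. Put
$$\mathcal U=\{U\le C_0\ell\},\qquad \mathcal R=\mathcal U\cap\{\text{all arches have length at most }\log^2\ell\}.$$
Then $\mathbb P_\ell(\mathcal R^c)$ is negligible. On $\mathcal U$ we have $\|H-m\|_\infty\le C\ell$ and, since $H''\ge-1$, also $\|H'\|_\infty^3\le C\ell$. Over an arch of length $T$ we have $|H'|\le T$.

**Lemma 4.3 (Capillary waves).** *Under $\mathbb P_\ell$, the $A_k$ converge in finite-dimensional law to independent standard normal vectors, and $\|H-m\|_\infty/\ell\to0$ in probability. Moreover, $\mathbb E_\ell[e^S;\mathcal U]\le C$ and $\mathbb E_\ell[e^{S/2};\mathcal U]\to2$.*

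We record two consequences of Lemma 4.2. First, (4.1) holds under $\mathbb P$, with the rate $\exp(-\int(p_z-H)_+)$. For bounded test functions that involve a bounded region and a bounded number of particles this follows by letting $\ell\to\infty$. The general case follows by monotone approximation.

Second, let $\omega^\uparrow(\gamma,z)$ be the length of the cell of $z$. If each of $\omega,\omega'$ is $\omega^\uparrow$ or some $\omega_g$, and $\phi$ is continuous, then
$$\frac1\ell\sum_z\phi(s_z/\ell)\,\omega\,\omega'\longrightarrow\langle\omega,\omega'\rangle\int_0^1\phi\qquad\text{in }L^2(\mathbb P_\ell).\tag{4.4}$$
To see this, note that removing $z$ changes $H$ only between the nearest other apexes. If these are at distance $d$, then $D_zH\le Cd^2$. So these flows are polynomially bounded in $d$, are determined by nearby arches, and vanish unless $z$ is exposed or of bounded depth. Their sums over unit intervals therefore have all moments bounded, under $\mathbb P$ and uniformly under $\mathbb P_\ell$. Now split the ring into blocks of large fixed length. Lemma 4.2 reduces each block average to the line, where the ergodic theorem applies.

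## 5 Stochastic geometry II: from droplets to interfaces

Section 5.1 approximates the surface of the halo by an envelope of parabolas. Section 5.2 computes the density of $\mu$ with respect to $\bar\nu$. From now on $\varepsilon>0$ is small and fixed. In Section 5.1 and Proposition 5.2 the constants do not depend on $\varepsilon$.

### 5.1 Approximation of the surface

Given a centre $o$, map $o+r(\cos t,\sin t)$ to
$$(s,y)=\Big(\lambda t,\ \frac{\kappa\beta}{2\lambda}(r^2-r_c^2)\Big).$$
This sends $\kappa\beta\,dz$ to $ds\,dy$, and its range lies above the level $-\lambda^2/2R_c$. Let $\mathcal N$ be the set of cylinder configurations whose part above this level comes from $\mathcal N_\varepsilon(o)$. On $\mathcal N$ the particles below this level do not affect $H$, and we ignore them.

For $\gamma\in\mathcal N_\varepsilon(o)$, the halo contains $B_{R_c-\varepsilon}(o)$ and is star-shaped. Its radial function $\varrho(t)$ is the maximum over the particles of $r\cos\theta+\sqrt{1-r^2\sin^2\theta}$, where $\theta$ is the angular distance to $t$. Put
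$$\hat H(\lambda t)=\frac\beta{2\lambda}\big(\varrho(t)^2-R_c^2\big),\qquad X=\beta(V-\pi R_c^2).$$
Then $X=\int\hat H\,ds$ and
$$\hat H(s)=\max_z\lambda^2K\Big(\frac{y_z}{\lambda^2},\frac{s-s_z}\lambda\Big).$$
The function $K$ does not depend on $\beta$, is analytic near the origin, and is even in its second variable. Using $r=r_c\sqrt{1+2R_cy/\lambda^2}$, we find $K(u,0)=u-\frac12u^2+O(u^3)$ and $\partial_2^2K(0,0)=-1$.

Put $\varphi(y)=\lambda^2K(y/\lambda^2,0)$ and $\Delta=\lambda^{-2}(\|H\|_\infty+\|H'\|_\infty^2)$. Let $\sigma_*$ be the uncentred Hardy-Littlewood maximal function of $|H'|$. It satisfies $\sigma_*\le\|H'\|_\infty$ and $\int\sigma_*^2\le CU$.

**Lemma 5.1.** *On $\mathcal N$ we have $\Delta\le C\varepsilon$ and $|\hat H-\varphi(H)|\le C\Delta\sigma_*^2$.*

*Proof.* By the definition of $\mathcal N_\varepsilon(o)$, any maximiser $z$ for $H(s)$ or for $\hat H(s)$ satisfies $|y_z|+(s-s_z)^2\le C\varepsilon\lambda^2$. This gives the first claim.

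The function $\tilde H=\varphi^{-1}(\hat H)$ is the envelope of kernels of the form
$$y-\tfrac12\sigma^2\big[1+O\big((|y|+\sigma^2)/\lambda^2\big)\big],\qquad \sigma=s-s_z.$$
The maximiser for $H(s)$ has $|\sigma|=|H'(s)|$. Inserting it gives $\tilde H\ge H-C\Delta\sigma_*^2$. The maximiser $z$ for $\tilde H(s)$ satisfies
$$\tilde H(s)+\tfrac13\sigma^2\le y_z\le H(s_z)\le H(s)+|\sigma|\sigma_*(s).$$
Hence $|\sigma|\le4\sigma_*(s)$ and $|y_z|\le C\lambda^2\Delta$. Therefore $\tilde H(s)\le p_z(s)+C\Delta\sigma_*^2\le H(s)+C\Delta\sigma_*^2$. ∎

### 5.2 The density

Let $\mathrm{bar}(\gamma)$ be the barycentre of the halo. To fix the centre we use the weights
$$w_o(\gamma)=\frac\beta{2r_c}\,e^{-|\hat A|^2/2}\,\mathbf 1_{\mathcal N_\varepsilon(o)}(\gamma),\qquad \hat A=\sqrt{\pi\beta/r_c}\,\big(\mathrm{bar}(\gamma)-o\big).$$
We always have $\int w_o\,do\le1$. If $\gamma$ lies in some $\mathcal N_{\varepsilon'}(o')$, with $\varepsilon'$ sufficiently small compared with $\varepsilon$, then this integral is $1-O(e^{-\beta/C})$.

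On $\mathcal N$ we have $\mu=e^{-\beta\Phi}e^{-X}Q$. Hence
$$|\mathbb T|\,w_o\,\mu=\mathcal Z\,W\,\bar\nu|_{\mathcal N},\qquad W=e^{Y-X-|\hat A|^2/2},\qquad \mathcal Z=|\mathbb T|\frac\beta{2r_c}e^{-\beta\Phi}Z_\ell\frac\Omega\ell.\tag{5.1}$$

**Proposition 5.2 (Density near the critical disk).** *On $\mathcal N$,*
$$\log W=\tfrac12[1+O(\Delta)]\,\xi^2+\tfrac12S+O(\Delta U),\tag{5.2}$$
$$|X-Y|\le C(\xi^2+U),\qquad |\xi|\le\frac{2|X|+CU}\Omega,\qquad \log W\le\frac{8X^2}{\Omega^2}+\frac U3.\tag{5.3}$$

*Proof.* Lemma 5.1 and (4.3) give
$$Y-X=\tfrac12[1+O(\Delta)](\xi^2+|A_1|^2+S)+O(\Delta U).$$
Next, $\mathrm{bar}(\gamma)-o=\frac1{3V}\int\varrho(t)^3(\cos t,\sin t)\,dt$. Here $V=\pi R_c^2[1+O(\Delta)]$ and
$$\varrho^3=\mathrm{const}+3R_c^3r_c\lambda^{-2}\big[H-m+O(\Delta|H-m|+\Delta\sigma_*^2)\big].$$
Since $|H-m|\le\sqrt{2\ell U}$ and $U\le C\varepsilon\Omega^2$, we obtain $\hat A=A_1+O(\Delta\sqrt U)$. Thus $|\hat A|^2=|A_1|^2+O(\Delta U)$, which proves (5.2).

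The first bound in (5.3) follows from the formula for $Y-X$. It implies the second because $|\xi|\le C\varepsilon\Omega$. Consequently $\xi^2\le8X^2/\Omega^2+C\varepsilon U$. The third bound now follows from (5.2) and $S\le U/2$. ∎

On $\mathcal U$ we have $\Delta\le C(|\xi|\ell^{-3/2}+\ell^{-1})$. Therefore, on $\mathcal N\cap\mathcal U$,
$$W\ge e^{\xi^2/4}/C\quad\text{for }|\xi|\le2\ell^{5/4},\qquad W=e^{\xi^2/2+S/2+o(1)}\quad\text{for bounded }\xi.\tag{5.4}$$
By Lemma 4.3, the term $o(1)$ is bounded and tends to $0$ in $\mathbb P_\ell$-probability, uniformly in $\xi$.

Let $\mathcal R'$ be the event that $\mathcal R$ holds and that $\gamma$ and all $\gamma-z$ lie in $\mathcal N$. Uniformly in $|\xi|\le2\ell^{5/4}$, its complement has negligible probability. Indeed, on $\mathcal R$ all particles lie in $B_{r_c+o(1)}(o)$, and in $B_{r_c-o(1)}(o)$ they form a Poisson process of intensity $\kappa\beta$.

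**Lemma 5.3.** *On $\mathcal N\cap\mathcal R$, for bounded $\xi$,*
$$\sum_{z:\,\gamma-z\in\mathcal N}|D_zX-D_zY|\le(\log\ell)^C.$$

*Proof.* Both $\gamma$ and $\gamma-z$ have $\Delta\le C/\ell$ and $\sigma_*\le2\log^2\ell$, and $D_zH\le C\log^4\ell$. Since $\varphi'=1+O(\Delta)$, Lemma 5.1 gives $|D_z\hat H(s)-D_zH(s)|\le(\log\ell)^C/\ell$. For fixed $s$ this difference vanishes unless $z$ is one of the two maximisers. Integrate over $s$. ∎

**Remark 5.4.** For large $C$, the event $\{|V-\pi R_c^2|\le C\beta^{-2/3}\}$ contains $\mathcal R'\cap\{|Y|\le\ell\}$ and is contained in $\{|X|\le\Omega\}$. By Lemmas 2.3 and 4.3 and (5.1)–(5.4), its $\mu$-measure is $\exp(-\beta\Phi+\beta^{1/3}\Psi+O(\log\beta))$. This identifies $\Psi$ with the surface entropy of [9].

## 6 Asymptotics of the capacity I: homogenisation

Section 6.1 exhibits an exactly divergence-free flow. Section 6.2 states that nearly optimal flows in (1.3) are nearly divergence-free on the ring. Section 6.3 constructs the localisation operators needed for the proof, which is given in Section 6.4.

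### 6.1 The flow of cell lengths

**Lemma 6.1.** *For $F\in L^1(\nu)$ we have $\int\sum_z\omega^\uparrow D_zF\,d\nu=0$. The same holds under $\mathbb P_\ell$ for bounded $F$ invariant under vertical shifts. Moreover, $\langle\omega^\uparrow,\omega_g\rangle=1$ for every local $g$.*

*Proof.* Clearly $\sum_z\omega^\uparrow=\ell$. Fix $\gamma$ and $s_z$, and put $u=Y(\gamma+z)-Y(\gamma)$. As $y_z$ increases, $u$ runs from $0$ to $\infty$, and $\partial u/\partial y_z=\omega^\uparrow(\gamma+z,z)$. Thus
$$\int\omega^\uparrow e^{-u}\,dz=\int\omega^\uparrow u\,e^{-u}\,dz=\ell .$$
By (4.1), the first two claims follow, and $\mathbb E_\ell\sum_z\omega^\uparrow D_zY=\ell$. On the ring $\omega_g=D_z(Y+\int_0^\ell g_s\,ds)$, so (4.4) gives the last claim. ∎

*Proof of Theorem 1.1.* The claims on $\alpha$ are part of Lemma 4.1. By Lemma 6.1 and Cauchy-Schwarz, $\|\omega^\uparrow\|^{-2}\le M\le\|\omega_0\|^2$. ∎

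### 6.2 The key estimate

Call a function *shallow* if it depends only on $H$ and on the particles of depth at most $\ell^3$.

**Proposition 6.2 (Homogenisation).** *There is an absolute constant $C$ with the following property. Let $g$ be local with $\|\omega_g\|^2\le M+\eta^2$. Let $f=f_\ell$ be shallow functions on the ring, invariant under vertical shifts, with $|f|\le1$ and $\mathbb E_\ell\Gamma(f)\le\ell^{-2}$. Then*
$$\limsup_{\ell\to\infty}\sqrt\ell\,\Big|\mathbb E_\ell\sum_z\omega_g\,D_zf\Big|\le C\eta .$$

Since $\|\omega_g+t\nabla g'\|^2\ge M$ for all $t\in\mathbb R$, we have
$$|\langle\omega_g,\nabla g'\rangle|\le\eta\,\|\nabla g'\|\qquad\text{for every local }g'.\tag{6.1}$$
The task is therefore to turn $f$ into a local function on the line without increasing its energy by more than a constant factor.

### 6.3 Cutting at good apexes

We work under $\mathbb P$ and put $n=\ell/100$. For an interval $A$ write
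$$\mathcal D(F)=\mathbb E\sum_{|s_z|\le9n}(D_zF)^2,\qquad [F]_A=\mathbb E\sum_{s_z\in A}\omega_gD_zF.$$

An apex $c$ is *good* if its cell contains $[s_c-1,s_c+1]$. This event depends only on the two adjacent arches and has positive probability. A configuration is *regular* if every interval of length $\log^2\ell$ in $[-\ell,\ell]$ contains two good apexes. Irregular configurations have negligible probability. For bounded shallow $F$, the number of non-zero terms in the sums above has polynomially bounded moments. So irregular configurations contribute negligibly to these sums.

For an apex $c$, let $F_c$ be the average of $F$ over a fresh independent sequence of arches to the right of $c$, with their Poisson particles. Along the apexes to the right of the origin, $F_c$ is a martingale. We denote its increment at the apex $i$ by $\delta_i$. If $z\ne c$, then
$$D_zF_c=(D_zF)_c\quad\text{for }s_z<s_c,\qquad D_zF_c=0\quad\text{for }s_z>s_c.\tag{6.2}$$

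Let $\mathsf r(b)$ be the last good apex in $[b-n/4,b]$, and let $\mathsf l(b)$ be the first good apex in $[b,b+n/4]$. Terms involving a cut that does not exist are read as $0$. For $t\in\{n,2n\}$ put
$$\mathsf R_tF=\frac1n\int_t^{t+n}F_{\mathsf r(b)}\,db .$$
Let $\mathsf L_t$ be the mirror image of $\mathsf R_t$. It resamples to the left of $\mathsf l(b)$, for $b\in[-t-n,-t]$.

Births can destroy an apex at an arbitrarily high rate. The next lemma shows that this does not happen for good apexes. We say that a new particle $z$ *covers* $s$ if $p_z(s)>H(s)$.

**Lemma 6.3.** *Let $i\le e$ be apexes, with $e$ good. Let $d=s_e-s_i$, and let $T_{\max}$ be the maximal length of an arch between them (zero if $i=e$). The total rate of births covering both $s_i$ and $s_e$ is at most*
$$8\exp\big(-(d^3/12-d^2T_{\max})_+\big).$$

*Proof.* Take two points at distance $d>0$. Parametrise $z$ by the values $u_1,u_2>0$ of $p_z-H$ at these points, so that $dz=du_1du_2/d$. Let $p$ be the parabola with $u_1=u_2=0$. Since $p-H$ is concave, its integral $B$ between the two points is non-negative. The area gained by the birth is at least $B+d(u_1+u_2)/2$. Hence the rate is at most $4d^{-3}e^{-B}$.

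If $i<e$, then $d\ge1$ and $B\ge d^3/12-d^2T_{\max}$. If $i=e$, then $z$ also covers $s_e-1$ or $s_e+1$, because $p_z-p_e$ is affine. Apply the bound twice with $d=1$. ∎

**Lemma 6.4 (Energy of a cut).** *For bounded shallow $F$,*
$$\mathcal D(\mathsf R_tF)\le C\big(\mathcal D(F)+\ell^{-2}\|F\|_\infty^2\big).$$

*Proof.* There are four steps.

**1. Decomposition.** Let $\gamma$ be regular, let $z\in\gamma$, and put $\gamma'=\gamma-z$. Every apex of $\gamma$ other than $z$ is an apex of $\gamma'$, and the same is true for good apexes. An apex of $\gamma'$ fails to be an apex of $\gamma$ exactly when $z$ covers it. Let $c$ and $c'$ be the cuts $\mathsf r(b)$ in $\gamma$ and $\gamma'$.

If $c'$ is an apex of $\gamma$, write
$$F_c(\gamma)-F_{c'}(\gamma')=D_zF_{c'}+(F_c-F_{c'})(\gamma).\tag{6.3}$$
Otherwise, let $a$ be the last apex of $\gamma'$ to the left of the cell of $z$. It is an apex of $\gamma$ with $s_a<s_z$. By (6.2),
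$$F_c(\gamma)-F_{c'}(\gamma')=(F_c-F_a)(\gamma)-(F_{c'}-F_a)(\gamma').\tag{6.4}$$
We bound separately the derivative, the increments in $\gamma$, and the increments in $\gamma'$.

**2. The derivative.** By (6.2), $D_zF_{c'}$ is a martingale along the apexes $c'$ to the right of $z$. Doob's inequality bounds its contribution to $\mathcal D(\mathsf R_tF)$ by $C\mathcal D(F)$.

**3. Increments in $\gamma$.** For an apex $i$ of $\gamma$, let $i',i'',i'''$ be the first three good apexes strictly to its right. Let $\Lambda_i$ be $1+s_{i'''}-s_i$ plus the number of exposed particles from $i$ to $i'''$. This variable has all moments and is independent of the configuration to the left of $i$.

Let $\mathcal P_i$ be the set of particles whose cell meets $[s_i,s_{i''}]$, or contains a point $s_j\pm1$ for some apex $j$ with $i\le j\le i''$. Then $|\mathcal P_i|\le3\Lambda_i$. We claim that if $\delta_i(\gamma)$ occurs in (6.3) or (6.4), then
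$$s_i\le b<s_{i''}\qquad\text{and}\qquad z\in\mathcal P_i.\tag{6.5}$$

None of $c,c',a$ lies to the left of the last good apex of $\gamma$, other than $z$, before $b$. So $[s_i,b]$ contains no good apex of $\gamma$ except possibly $z$. This gives the first assertion. For the second there are three possibilities.

- If $c=z$ is the right end of the range of increments, then $z$ is an apex in $[s_i,b]$.
- If $c<c'$ in (6.3), then $c'$ is good in $\gamma'$ but not in $\gamma$, and it is still an apex. So the cell of $z$ contains $s_{c'}-1$ or $s_{c'}+1$.
- If $c\le a$ in (6.4), then the cell of $z$ contains $s_{c'}\in[s_i,b]$.

This proves (6.5). After averaging over $b$, these increments are bounded by $n^{-1}\sum_{i:\,z\in\mathcal P_i}\Lambda_i|\delta_i|$.

If $z\in\mathcal P_i$, then the cell of $z$ lies to the left of $s_{i'''}-1$. Hence $z\notin\mathcal P_j$ for $j>i'''$. So the rank of $i$ in the last sum, counted from the right, is at most $\Lambda_i$. Apply the inequality
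$$\Big(\sum_kx_k\Big)^2\le2\sum_kk^2x_k^2\tag{6.6}$$
and sum over $z$. The contribution is at most
$$\frac C{n^2}\,\mathbb E\sum_i\Lambda_i^5\delta_i^2\le\frac C{n^2}\,\mathbb E\sum_i\delta_i^2\le\frac C{n^2}\|F\|_\infty^2.$$

**4. Increments in $\gamma'$.** Let $e$ be the last good apex of $\gamma'$ covered by $z$, and let $e'$ be the next good apex. If $\delta_i(\gamma')$ occurs in (6.4), then $i\le e$, the apex $i$ is covered, and $s_i\le b<s_{e'}$. Let $k(i,e)$ be the number of apexes from $i$ to $e$. By (6.6), the Mecke formula on the line and Lemma 6.3, the contribution is at most
$$\frac C{n^2}\,\mathbb E\sum_i\delta_i^2\sum_{e}k(i,e)^2(s_{e'}-s_i)^2\exp\big(-(d^3/12-d^2T_{\max})_+\big).$$
Here $e$ runs over $i$ and the good apexes to its right.

The inner sum is independent of the configuration to the left of $i$, and it has finite mean. Indeed, for the $j$-th good apex after $i$ we have $d\ge j$. Either $T_{\max}\ge j/24$, which has exponentially small probability in $j$, or the exponential is at most $e^{-j^3/24}$. So this contribution is also at most $Cn^{-2}\|F\|_\infty^2$. ∎

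**Lemma 6.5 (A distant cut is invisible).** *Let $F$ be shallow, with $\|F\|_\infty\le C$ and $\mathcal D(F)\le C\ell^{-2}$. If $A\subset[-9n,t-n/2]$, then*
$$[\mathsf R_tF]_A=[F]_A+o(\ell^{-1/2}).$$

*Proof.* Let $\mathcal G$ be the event that every interval of length $\log^2\ell$ in $[-\ell,t-n/4]$ contains an apex. Its complement contributes negligibly. On $\mathcal G$, removing a particle with $s_z\in A$ changes no cut $\mathsf r(b)$ with $b\ge t$. Moreover, $\mathbf 1_{\mathcal G}\,\omega_g(\gamma,z)$ is determined by the configuration to the left of any apex $c$ with $s_c\ge t-n/4$.

Put $\Theta=\mathbf 1_{\mathcal G}\sum_{s_z\in A}\omega_gD_zF$. By (6.2), up to a negligible error, $[\mathsf R_tF]_A$ is the average over $b$ of $\mathbb E\,\Theta_{\mathsf r(b)}$.

Given the configuration to the left of $c$, the probability that $c$ is the last good apex before $b$ has the form
$$\mathbf 1\{[s_c-1,s_c]\subset\text{cell of }c\}\,\varpi(b-s_c),$$
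where $\varpi$ decays exponentially and vanishes on $(-\infty,0)$. Let $\chi_b$ be the sum of these expressions over all apexes $c$. Then $\mathbb E\,\Theta_{\mathsf r(b)}=\mathbb E[\Theta\chi_b]$ up to a negligible error.

The process $(\chi_b)$ does not depend on $\ell$. It is stationary and ergodic, with mean $1$ and all moments. Its average $\bar\chi$ over $[t,t+n]$ therefore tends to $1$ in $L^4$. Finally,
$$\mathbb E|\Theta(\bar\chi-1)|\le\|\bar\chi-1\|_4\,\Big\|\sum_{s_z\in A}\omega_g^2\Big\|_2^{1/2}\,\mathcal D(F)^{1/2}=o(\ell^{-1/2}).\qquad∎$$

By reflection symmetry, Lemmas 6.4 and 6.5 have mirror versions for $\mathsf L_t$.

### 6.4 Proof of Proposition 6.2

**1. From the ring to the line.** Averaging over rotations, we may assume that $f$ is rotation invariant. For apexes $a<c$ on the line at distance at most $\ell/2$, put
$$f_{a,c}=\rho_\ell\cdot\mathbb E_\ell[f\mid\text{piece from }a\text{ to }c].$$
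Let $c_\pm$ be the first apexes beyond $\pm10n$. Put $F=f_{c_-,c_+}$ if both lie in $[-11n,11n]$, and $F=0$ otherwise.

Removing a particle from the interior of a piece does not change its displacement. It therefore changes neither $\rho_\ell$ nor the conditional law of the rest of the ring. By Lemma 4.2 and Jensen's inequality,
$$\|F\|_\infty\le C,\qquad \mathcal D(F)\le C\ell^{-2},\qquad [F]_{(-n,0]}=\frac n\ell\,\mathbb E_\ell\sum_z\omega_gD_zf+\text{negligible}.\tag{6.7}$$

**2. Local functions.** For $t,t'\in\{n,2n\}$ define
$$g^{t,t'}=\frac1{n^2}\int_{-t-n}^{-t}db\int_{t'}^{t'+n}db'\;f_{\mathsf l(b),\mathsf r(b')}.$$
This is a local function. On regular configurations, and after the removal of one particle from them, it agrees with both $\mathsf L_t\mathsf R_{t'}F$ and $\mathsf R_{t'}\mathsf L_tF$ up to a uniformly negligible error. This follows from the tower property and the last claim of Lemma 4.2. Two applications of Lemma 6.4 give $\mathcal D(g^{t,t'})\le C\ell^{-2}$.

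Put $g'=g^{n,2n}-g^{n,n}$. On regular configurations $D_zg'=0$ for $|s_z|>4n$. By stationarity and Cauchy-Schwarz, up to negligible errors,
$$\langle\omega_g,\nabla g'\rangle=[g']_{(-8n,8n]},\qquad \|\nabla g'\|^2\le C\ell\,\mathcal D(g')\le C/\ell.\tag{6.8}$$

**3. Cancellation of the boundary terms.** Write $\approx$ for equality up to $o(\ell^{-1/2})$. Lemma 6.5, applied to $\mathsf L_nF$, gives $[g']_{(-8n,0]}\approx0$. Since $g^{n,2n}$ is the translate of $g^{2n,n}$ by $n$, the mirror version of that lemma gives
$$[g^{n,2n}]_{(0,8n]}=[g^{2n,n}]_{(-n,7n]}\approx[\mathsf R_nF]_{(-n,7n]},\qquad [g^{n,n}]_{(0,8n]}\approx[\mathsf R_nF]_{(0,7n]}.$$
Subtracting, and using Lemma 6.5 once more, we obtain
$$[g']_{(-8n,8n]}\approx[\mathsf R_nF]_{(-n,0]}\approx[F]_{(-n,0]}.$$
Combine this with (6.1), (6.7) and (6.8). ∎

## 7 Asymptotics of the capacity II: matching bounds

Put
$$\mathfrak c_\beta=\frac{\Omega^2}{\ell\,\mathcal Z}\,\mathrm{cap}.$$
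By (5.1) and Lemma 4.1, Proposition 2.1 is equivalent to $\mathfrak c_\beta\to2M/\sqrt{2\pi}$. Section 7.1 proves the upper bound with a test function. Section 7.2 proves the lower bound with the two flows of Section 6.

### 7.1 Upper bound

Fix a local $g$, a number $K\ge1$, and a smooth $\psi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,-K]$ and $0$ on $[K,\infty)$. Let $G_o$ be the function $\int_0^\ell g_s\,ds$, read in the coordinates centred at $o$. Put
$$\hat G=\int w_oG_o\,do,\qquad f=\psi\Big(\frac{X+\hat G}\Omega\Big).$$
Since $|\hat G|\le C\ell=o(\Omega)$, we have $f(\emptyset)=1$ and $f|_\blacksquare=0$. Thus $\mathrm{cap}\le\mathcal E(f)$. We estimate $\mathcal E(f)$ in three steps.

**1. Discarding pairs.** We may discard any set of pairs whose $\mu^\sharp$-measure is $\mathcal Z$ times a negligible factor. If $D_zf\ne0$, then $X(\gamma-z)\le2K\Omega$ and $X(\gamma)\ge-2K\Omega$. By Lemma 2.3 we may assume that $\gamma$ and $\gamma-z$ lie in a common $\mathcal N_{\varepsilon'}(o')$, with $\varepsilon'$ much smaller than $\varepsilon$. By a Poisson tail bound we may also assume that $\gamma$ has at most $C\beta$ particles.

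Insert the weights $w_o(\gamma-z)$ and use (2.2), (5.1) and (5.3). The pairs with $X(\gamma-z)<-4K\Omega$ have measure at most
$$C\beta\mathcal Z\int_{\mathcal N\cap\{|X|>4K\Omega\}}e^{-|X|/2+8X^2/\Omega^2+U/3}\,d\bar\nu\le\mathcal Z\,e^{-K\Omega+C\ell},$$
because $|X|\le C\varepsilon\Omega^2$ on $\mathcal N$. The remaining pairs with $X(\gamma)>4K\Omega$ have $e^{-D_zX}\le e^{-2K\Omega}$, and obey the same bound. So we may assume that $|X(\gamma)|\le4K\Omega$.

**2. Freezing the centre.** Removing $z$ moves the barycentre by at most $CD_zV$. Hence $\int|D_zw_o|\,do\le C\beta^{-1/2}D_zX+e^{-\beta/C}$, and
$$|D_z(X+\hat G)|\le\int w_o(\gamma)\big(|D_z(X+G_o)|+C\ell^{-1/2}D_zX\big)\,do+e^{-\beta/C}.$$
Here the integral is restricted to those $o$ for which $\mathcal N_\varepsilon(o)$ contains both $\gamma$ and $\gamma-z$.

Let $\psi^*$ be the supremum of $|\psi'|$ over $\Omega^{-1}[X(\gamma-z)-C\ell,\,X(\gamma)+C\ell]$. Jensen's inequality, translation invariance and (5.1) give
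$$\mathfrak c_\beta\le o(1)+\int_{\mathcal N\cap\{|X|\le4K\Omega\}}\frac W\ell\sum_z(\psi^*)^2\big(|D_z(X+G_o)|+C\ell^{-1/2}D_zX\big)^2\,d\bar\nu .$$
The sum runs over the retained pairs and is polynomially bounded in $\ell$.

**3. Passing to the limit.** By (5.3) and the choice of $C_0$, the complement of $\mathcal U$ contributes negligibly. On $\mathcal U$, the variable $\xi$ is bounded, and $W$ is bounded in $L^2$ by (5.4) and Lemma 4.3. So $\mathcal U\setminus\mathcal R$ also contributes negligibly.

On $\mathcal R$ we have $\psi^*=|\psi'(\xi)|+o(1)$, and Lemma 5.3 allows us to replace $D_zX$ by $D_zY$. By (4.4), (5.4) and Lemma 4.3,
$$\limsup_{\beta\to\infty}\mathfrak c_\beta\le2\|\omega_g\|^2\int\psi'(\xi)^2e^{\xi^2/2}\,d\xi .$$
The infimum over $g$, $K$ and $\psi$ is $2M/\sqrt{2\pi}$. ∎

In particular, $\mathfrak c_\beta\le C$ and $\mathrm{cap}\le e^{-\beta\Phi+C\ell}$.

### 7.2 Lower bound

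Fix a centre and view $f=h\mathbf 1_{\mathcal N}$ as a function on the cylinder. It is shallow and takes values in $[0,1]$. Since $\int w_o\,do\le1$ and $h$ is translation invariant, (5.1) gives
$$\frac{\Omega^2}\ell\int_{\mathcal R'}\Gamma(f)\,W\,d\bar\nu\le\mathfrak c_\beta.\tag{7.1}$$
In all integrals below, the complement of $\mathcal R'$ contributes negligibly. We use the product rule
$$D_z(f\phi)=\phi(\gamma-z)\,D_zf+f\,D_z\phi.\tag{7.2}$$
Let $\bar f(\xi)$ be the $\mathbb P_\ell$-average of $f$ at given $\xi$, and fix a smooth probability density $\chi$ supported in $[0,1]$. There are three steps.

**1. Far from the saddle.** Put $\Xi=\ell^{5/4}$ and let $|\xi|\in[\Xi,\Xi+1]$. On $\mathcal U$ all particles lie below the height $m+C\ell$. This height corresponds to a radius $r$ for which $r-r_c$ has the sign of $\xi$ and is of order $\ell^{-1/4}$.

The restriction of $Q$ to configurations below a height $y$ is $e^{\ell y}$ times a Poisson law. So on each of the two ranges of $\xi$ we have $\bar\nu|_{\mathcal U}\le e^{C\ell^2}\pi_{B_r}$ for one such $r$. The right-hand side of (2.3) is at most $\exp(-\ell^{5/2}/C)$. Therefore
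$$\int_\Xi^{\Xi+1}\big[\bar f(\xi)+1-\bar f(-\xi)\big]\,d\xi\to0.\tag{7.3}$$

**2. Near the saddle.** Let $\psi$ have compact support and $\psi'=\chi(\cdot-K)-\chi(\cdot-\Xi)$. Apply Lemma 6.1 to $f\psi(\xi)$ and expand with (7.2). By Taylor's formula and (4.4),
$$\frac\Omega\ell\int f\sum_z\omega^\uparrow D_z\psi\,d\bar\nu=\int\bar f\,\psi'\,d\xi+o(1).$$
By Cauchy-Schwarz, (7.1) and the first bound in (5.4), the other term, with the same normalisation, is at most $\epsilon_K+o(1)$ in absolute value. Here
$$\epsilon_K=C\Big(\int_{K-1}^\infty e^{-\xi^2/4}\,d\xi\Big)^{1/2}.$$
The same argument applies on the negative side. Together with (7.3), we get
$$\int\big[\bar f(\xi)+1-\bar f(-\xi)\big]\,\chi(\xi-K)\,d\xi\le2\epsilon_K+o(1).\tag{7.4}$$

**3. Across the saddle.** Now let $\psi$ have compact support and $\psi'(\xi)=\chi(-\xi-K)-\chi(\xi-K)$. Let $\Upsilon(A_2,\dots,A_k)$ be smooth and compactly supported, with
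$$0\le\Upsilon\le\exp\Big(\frac12\sum_{j=2}^k|A_j|^2/j^2\Big).$$
Let $\bar\Upsilon$ be its mean under the standard normal law. The supremum of $\bar\Upsilon$ over all $k$ and $\Upsilon$ is $2$. Choose a local $g$ with $\|\omega_g\|^2\le M+\eta^2$, where $\eta\le1$.

Integrate $f\psi\Upsilon$ over vertical shifts with respect to $d\xi$. The result is bounded, shallow and invariant under vertical shifts. Its energy under $\mathbb P_\ell$ is $O(\ell^{-2})$, by (7.1), (5.4) and the bound $|D_z\xi|+|D_zA_j|\le C_jD_zY/\Omega$. Proposition 6.2 therefore gives
$$\limsup_{\beta\to\infty}\frac\Omega\ell\Big|\int\sum_z\omega_gD_z(f\psi\Upsilon)\,d\bar\nu\Big|\le C_{K,\Upsilon}\,\eta,\tag{7.5}$$
with a constant that does not depend on $g$.

Expand with (7.2). On $\mathcal R$, the increment $D_zA_j$ is a constant multiple of
$$\Omega^{-1}\big[(\cos\tfrac{js_z}\lambda,\sin\tfrac{js_z}\lambda)+o(1)\big]D_zY.$$
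The trigonometric weights have mean zero. So by (4.4) only the derivative in $\xi$ survives:
$$\frac\Omega\ell\int f\sum_z\omega_gD_z(\psi\Upsilon)\,d\bar\nu=\langle\omega_g,\omega_0\rangle\int f\psi'\Upsilon\,d\bar\nu+o(1).$$
By (6.1), $\langle\omega_g,\omega_0\rangle=\|\omega_g\|^2-\langle\omega_g,\nabla g\rangle=M+O(\eta)$. By (7.4) and Lemma 4.3, the last integral is at least $\bar\Upsilon-2\epsilon_K\|\Upsilon\|_\infty-o(1)$.

For the other term, use Cauchy-Schwarz with the weight $W$. By (7.1), (5.4), (4.4) and $\Upsilon^2e^{-S/2}\le\Upsilon$,
$$\frac\Omega\ell\Big|\int\sum_z\omega_g\,(\psi\Upsilon)(\gamma-z)\,D_zf\,d\bar\nu\Big|\le\big(\mathfrak c_\beta\,\|\omega_g\|^2\sqrt{2\pi}\,\bar\Upsilon\big)^{1/2}+o(1).$$

Insert both estimates into (7.5). Let $\beta\to\infty$, then $\eta\downarrow0$, then $K\to\infty$. This gives
$$M\bar\Upsilon\le\Big(\liminf_{\beta\to\infty}\mathfrak c_\beta\;M\sqrt{2\pi}\,\bar\Upsilon\Big)^{1/2}.$$
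Letting $\bar\Upsilon\uparrow2$, we obtain $\liminf\mathfrak c_\beta\ge2M/\sqrt{2\pi}$. This proves Proposition 2.1, and with it Theorems 1.2 and 1.3. ∎

## Appendix A Proof of the equilibrium lemmas

### Proof of Lemma 4.1

Call a segment *positive* if $v>0$, *negative* if $w<0$, and *crossing* otherwise. An arch consists of some negative segments, then one crossing segment, then some positive segments. Let $m_+(x)$ and $m_0(x)$ be the integrals of $e^{-x(w-v)}$ against (1.1) over positive and crossing segments. Negative segments also give $m_+(x)$. Whenever $m_+(x)<1$,
$$m_0(x)\le\int e^{-xT}d\mathfrak a\le\frac{m_0(x)}{(1-m_+(x))^2}.$$

The length $\vartheta$ of a segment has weight density $\sqrt{2\pi\vartheta}\,e^{-\vartheta^3/24}$. Its total mass is $4\pi/\sqrt3$, and its first moment is $\frac13\sqrt{2\pi}\,24^{5/6}\,\Gamma(\frac56)<13.4$. The substitution $v=tw$ gives
$$m_+(0)=2\int_0^1\frac{dt}{1+t+t^2}=\frac{2\pi}{3\sqrt3}<1.21,\qquad m_0(0)=\frac{8\pi}{3\sqrt3}>4.83 .$$
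By Jensen's inequality, $m_0(\frac12)\ge4.83\,e^{-1.39}>1$. Positive segments have length density at most $\sqrt{\pi\vartheta/2}$, and $e^{-\vartheta/2}\le e^{-1/2}+(1-e^{-1/2})(1-\vartheta)_+$. Hence
$$m_+(\tfrac12)\le1.21\,e^{-1/2}+(1-e^{-1/2})\tfrac4{15}\sqrt{\pi/2}<0.9 .$$

So the left-hand side of (1.2) is finite and larger than $1$ at $\frac12$, and it decreases continuously to $0$. This gives a unique $\alpha>\frac12$, and the exponential tails. Let $q(t,y)$ and $q(t)$ be the densities of the displacement and of the length of an arch. The crossing segment has bounded densities, so
$$q(t,y)+q(t)\le Ce^{-t/C}.\tag{A.1}$$

Now allow the total height increment around the ring to take an arbitrary value $y$. The shear $\Delta y_i\mapsto\Delta y_i+y\vartheta_i/\ell$ preserves the constraints and adds $y^2/2\ell$ to $U$. The total weight therefore becomes $Z_\ell\sqrt{2\pi\ell}$.

A cyclic sequence without an apex has only positive or only negative segments. Since $m_+(\frac12)<1$, such sequences contribute $O(\ell e^{\ell/2})$. The others decompose into arches and contribute
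$$e^{\alpha\ell}\sum_{k\ge1}\frac\ell k\,q^{*k}(\ell)=e^{\alpha\ell}\Big[\ell q(\ell)+\int_0^\ell tq(t)\sum_{k\ge1}q^{*k}(\ell-t)\,dt\Big].$$
By the renewal density theorem [7, Section XI.3], $\sum_kq^{*k}$ is bounded and tends to $1/\bar T$, where $\bar T$ is the mean length. So the bracket tends to $1$.

Finally, insert the factor $e^{N+U/2}$, drop the constraints, and carry out the Gaussian integrals over the heights. Each segment then contributes at most a constant. The total is at most $\sum_N(C\ell)^N/N!=e^{C\ell}$. ∎

### Proof of Lemma 4.2

Let $u(t,y)=\sum_{k\ge1}q^{*k}(t,y)$. Summing over the ways to close the ring gives
$$\rho_\ell(t,y)=\bar T\,u(\ell-t,-y)\,e^{\alpha\ell}/Z_\ell .$$

The height increment of an arch has mean $0$ by reflection symmetry, and it is bounded by $T^2$. By (A.1) the local limit theorem for bounded densities applies [7, Section XV.5]. Thus $k\,q^{*k}$, suitably centred and scaled, converges uniformly to a Gaussian density.

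Split $k\ge2$ arches into two halves. If the total length is $t$, then one half deviates from its mean length by at least $|t-k\bar T|/2$. The other half has density at most $C/k$. Chebyshev's inequality gives $q^{*k}(t,y)\le C(t-k\bar T)^{-2}$. So the terms with $|t-k\bar T|>K\sqrt t$ contribute at most $C/(K\sqrt t)$ to $u$.

It follows that $u(t,y)\le C/\sqrt{1+t}$, and that $\sqrt t\,u(t,y)$ tends to a constant, locally uniformly in $y$. Hence $\rho_\ell\le C$, and $\rho_\ell$ tends locally uniformly to a constant.

The renewal measure of $[0,\ell]$ is $O(\ell)$. By (A.1), the sequences containing an arch longer than $\log^2\ell$ therefore contribute at most $C\ell^2e^{-\log^2\ell/C}$ to $u(t,y)$ for $t\le\ell$. This proves both negligibility claims. It also shows that the limiting constant is $1$, because the arch above the origin has total probability $1$ under both laws. ∎

### Proof of Lemma 4.3

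Let $\bar y$ be the piecewise linear interpolation of the exposed particles. Since $\int(\bar y-H^-)=\sum_i\vartheta_i^3/12$, equation (4.2) gives $\int|H-\bar y|\le3U$. For a smooth periodic function $\zeta$ with $\epsilon=\|\zeta''\|_\infty$, put
$$I_\zeta=\int\zeta'\bar y'\,ds=\sum_i\frac{\Delta\zeta_i\Delta y_i}{\vartheta_i},\qquad Q_\zeta=\sum_i\frac{(\Delta\zeta_i)^2}{\vartheta_i}.$$
Then $|I_\zeta-\int\zeta'H'|\le3\epsilon U$ and $0\le\int\zeta'^2-Q_\zeta\le24\epsilon^2U$.

Let $Z^{(a)}$ be the partition function with the modified constraints
$$\frac{\Delta y_{i+1}}{\vartheta_{i+1}}-\frac{\Delta y_i}{\vartheta_i}<\frac a2(\vartheta_i+\vartheta_{i+1}),$$
so that $Z^{(1)}=Z_\ell$. Completing the square and substituting $y_i\mapsto y_i+\zeta(s_i)$ gives
$$Z^{(1-\epsilon)}/Z_\ell\le\mathbb E_\ell\,e^{I_\zeta-Q_\zeta/2}\le Z^{(1+\epsilon)}/Z_\ell.$$

Rescale the heights by $a$. For $\epsilon\le\frac12$, the right-hand side is at most $\mathbb E_\ell(1+\epsilon)^N\le e^{C\epsilon\ell}$. The left-hand side is at least $\mathbb E_\ell(1-\epsilon)^N\ge e^{-C\epsilon\ell}$. Both bounds use Lemma 4.1 and Jensen's inequality. The upper bound persists for $\epsilon>\frac12$, because $Z^{(\infty)}\le e^{C\ell}$.

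Take $\zeta=\sum_ka_k\cdot e_k$. Then $\int\zeta'H'=\sum_ka_k\cdot A_k$ and $\int\zeta'^2=\sum_k|a_k|^2$, while $\epsilon\le C\ell^{-3/2}\sum_kk|a_k|$. For a fixed finite sequence $(a_k)$, the bounds for $\zeta$ and $2\zeta$ give $\mathbb E_\ell e^{I_\zeta}\to\exp(\frac12\sum_k|a_k|^2)$. This proves the normal limit. For every finite sequence they give
$$\mathbb E_\ell\Big[\exp\sum_ka_k\cdot A_k;\ \mathcal U\Big]\le\exp\Big(\frac12\sum_k|a_k|^2+\frac C{\sqrt\ell}\sum_kk|a_k|\Big).\tag{A.2}$$

Insert $a_k=\sqrt2\,\mathsf g_k/k$ for $2\le k\le\sqrt\ell$, with independent standard normal vectors $\mathsf g_k$, and average over these vectors. This yields
$$\mathbb E_\ell\Big[\exp\sum_{2\le k\le\sqrt\ell}\frac{|A_k|^2}{k^2};\ \mathcal U\Big]\le\prod_{2\le k\le\sqrt\ell}\frac{1+C\ell^{-1/2}}{1-2/k^2}\le C.$$
On $\mathcal U$ the remaining terms of $S$ add up to at most $2U/\ell\le2C_0$. Hence $\mathbb E_\ell[e^S;\mathcal U]\le C$.

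Applied to a single mode, (A.2) gives $\mathbb E_\ell[|A_k|^2;\mathcal U]\le C(1+k^2/\ell)$. Use this for $k\le\ell^{2/3}$ and (4.3) for larger $k$. The terms of $S$ with $k>k_0$ then have expectation at most $C(k_0^{-1}+\ell^{-1/3})$ on $\mathcal U$. So $S$ converges in law, and uniform integrability gives
$$\mathbb E_\ell[e^{S/2};\mathcal U]\to\prod_{k\ge2}(1-k^{-2})^{-1}=2.$$

Finally, $\|H-m\|_\infty^3\le C\|H'\|_\infty\int(H-m)^2$. On $\mathcal R$ this is at most $C\ell^2(\log\ell)^2(|A_1|^2+S)$, which is $o(\ell^3)$ in probability. ∎
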